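\documentclass{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}

\newcommand{\mon}{\operatorname{mon}}
\newcommand{\tp}{\operatorname{tp}}
\newcommand{\dom}{\operatorname{dom}}
\newcommand{\dia}[1]{\langle #1\rangle}

\title{The Cost of Guarded Transformation in the Modal Mu-Calculus}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
A guarded transformation rewrites a $\mu$-calculus formula so that every recursion passes through a modal operator. We show that the optimal output size of such a transformation is $n^{\Theta(\log n/\log\log n)}$ for hierarchical equation systems, for formulas in vectorial form, and for formulas measured by the size of their closure. In particular, no polynomial guarded transformation exists in these settings. The lower bound is unconditional and holds for closed formulas over a fixed signature. The upper bound is smaller than what universal trees can give. Along the way we show that the monotone circuit complexity of parity games is $n^{\Theta(\log n/\log\log n)}$.
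\end{abstract}

\maketitle

\section{Introduction}

A formula of the modal $\mu$-calculus \cite{Koz} is \emph{guarded} if every path from the binder of a variable to an occurrence of that variable passes a modal operator. Thus $\mu X.q\vee\dia aX$ is guarded, and $\mu X.\nu Y.(q\wedge X)\vee[a]Y$ is not. Tableaux, translations into automata and completeness proofs often assume guarded input, so one needs to know how much a formula must grow when it is made guarded.

Bruse, Friedmann and Lange \cite{BFL} showed that procedures believed to be polynomial are exponential. They also proved that a polynomial-time guarded transformation for vectorial formulas, or for hierarchical equation systems (HES), would solve parity games in polynomial time \cite[Thm.~4.2]{BFL}. Kupke, Marti and Venema \cite{KMV,KMV2} carried the exponential upper bound and this hardness result over to closure size, and left open whether polynomial size is possible. A polynomial construction is known when the input is a plain formula, measured by its number of subformulas, and the output may be an HES \cite{SN,KMV}.

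Parity games have since been solved in quasi-polynomial time \cite{Cal,JL}, and the method of universal trees has been extended to nested fixpoints \cite{ANP,HS,JMT}. A guarded transformation of size $n^{O(\log n)}$ is implicit in that work. The method cannot give more, because universal trees have size $n^{\Omega(\log n)}$ \cite{Cze}. Recent preprints give polynomial-time algorithms for parity games; see Comin \cite{Com}, who builds on work of OpenAI. We do not use these algorithms, but they leave the hardness result without force as evidence against a polynomial transformation.

We show that there is nevertheless no such transformation, and that the optimal size is
\[
n^{\Theta(\log n/\log\log n)}
\]
(Theorem~\ref{thm:main}). The reason is that guarded transformation is governed by the size of \emph{monotone} circuits for parity games, which we determine.

Section~\ref{sec:prel} fixes the notation. Section~\ref{sec:upper} constructs small monotone circuits and derives the transformation. Section~\ref{sec:lower} proves the matching lower bound for circuits and transfers it to guarded systems, which may use negated propositions. Section~\ref{sec:concl} discusses consequences and what remains open.

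\section{The Modal $\mu$-Calculus}\label{sec:prel}

We write $[n]=\{1,\dots,n\}$. Logarithms are binary. The \emph{density} of a subset of a finite set is the fraction of the elements that it contains.

\subsection{Equation Systems and Their Games}

We present an HES as a finite directed graph with an entry node. Leaves are labelled by constants, literals $q,\overline q$ or free variables. Any other node is labelled $\vee$ or $\wedge$ and has one or two successors, or is labelled $\dia a$ or $[a]$ and has one successor. Each node $u$ has a priority $\Omega(u)\in[d]$. The \emph{size} is the number $n$ of nodes, and we may assume $d\le n+1$. The system is \emph{closed} if it has no free variables.

The meaning of an HES on a labelled transition system (LTS) is given by the usual game on pairs of a state and a node. Verifier moves at $\vee$ and $\dia a$, and Refuter moves at $\wedge$ and $[a]$. A modal move also follows an $a$-transition, and a player who has none to follow loses. Verifier wins at a leaf if its label is true in the current state. She wins an infinite play if the highest priority occurring infinitely often is even. The system holds in a state if she wins from that state and the entry node. These games are positionally determined \cite{EJ}.

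Up to a constant factor in size, this is the notion of HES in \cite{BFL}, where the size of an equation is its number of distinct subformulas. Nodes correspond to variables and subformulas, odd and even priorities to $\mu$- and $\nu$-blocks, and higher priorities to outer blocks. The graphs are essentially the parity formulas of \cite{KMV}.

\subsection{Guardedness}

An HES is \emph{guarded} if every cycle contains a modal node. Written as equations, it is \emph{$\varepsilon$-free} if every bound variable on a right-hand side lies under a modal operator. Such a system is guarded. A \emph{guarded transformation} maps each HES to an equivalent guarded one.

\subsection{Boolean Systems and Monotone Circuits}

An HES is \emph{Boolean} if it has neither modal nodes nor literals. It is then a parity game in which free variables $z_1,\dots,z_N$ say who wins at the leaves, and it computes a monotone function $f\colon\{0,1\}^N\to\{0,1\}$. Let $\mon(f)$ be the least number of gates, inputs included, in a circuit for $f$ with binary $\wedge$ and $\vee$. Constants can be eliminated if $f$ is not constant.

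The following is the dag-like form of the Karchmer--Wigderson correspondence \cite{KW}, due to Razborov \cite{Raz}; see also Sokolov \cite{Sok}. A \emph{rectangle} is a product set.

\begin{proposition}\label{prop:kw}
Let $f$ be monotone and not constant. Suppose there is a partially ordered set of $S$ states, each with a rectangle in $f^{-1}(1)\times f^{-1}(0)$, and that one of the rectangles is the whole product. Suppose each state has a deterministic protocol with at most $c$ bits of communication that does the following for every $(x,y)$ in its rectangle, where Alice holds $x$ and Bob holds $y$. It outputs either an index $i$ with $x_i=1$ and $y_i=0$, or a smaller state whose rectangle contains $(x,y)$. Then $\mon(f)\le 2^{c+1}S$.
\end{proposition}

\begin{proof}
Discard the protocol nodes that no input reaches. Turn Alice's nodes into $\vee$-gates and Bob's into $\wedge$-gates. Identify each protocol leaf with the input $z_i$, or with the root of the protocol of the state, that it outputs. The result is acyclic. By induction, each gate is $1$ on Alice's side and $0$ on Bob's side of the rectangle of inputs reaching it.
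\end{proof}

\section{Upper Bounds}\label{sec:upper}

\subsection{Boolean Systems}

Succinct progress measures \cite{JL} describe a signature by $\log n$ priority levels, each of which halves a set of candidates. We use the signatures of both players, and name a level only when a set of candidates shrinks by a factor of $\sqrt{\log n}$. Of the levels in between we keep only a guess at their relative order, together with two weighted sums which ensure that correcting the guess is progress.

\begin{theorem}\label{thm:circuit-upper}
If $f$ is computed by a Boolean HES of size $n$, then $\mon(f)\le n^{O(\log n/\log\log n)}$.
\end{theorem}

\begin{proof}
Assume that $n\ge4$ and that $f$ is not constant. We apply Proposition~\ref{prop:kw}. Alice fixes Verifier's winning region $W_A$ for her input and a positional strategy that wins on all of it. Bob does the same for Refuter, with region $W_B$. The entry node lies in $W_A\cap W_B$, and a leaf in $W_A\cap W_B$ gives an index as required.

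\emph{Signatures.} We use a standard progress measure \cite{EJ,Jur}. For $u\in W_A$ and odd $p$, let $s_p(u)$ be the largest number of nodes of priority $p$ on a path from $u$ that follows Alice's strategy and meets no higher priority. Then $s_p(u)\le n$. A move $u\to v$ that follows the strategy does not increase $s_p$ for $p>\Omega(u)$, and decreases it for $p=\Omega(u)$. For even $p$, define $s_p$ on $W_B$ in the same way from Bob's strategy.

Consider bit strings of length $K=d\lceil\log(n+1)\rceil$, divided into blocks for the priorities $d,d-1,\dots,1$. Alice \emph{owns} the positions in the blocks of odd priorities, and Bob owns the others. Let $\alpha(u)$ contain the binary numerals $s_p(u)$ in Alice's blocks and zeros elsewhere. Define $\beta(u)$ likewise for Bob, and let $\sigma(u)$ be the bitwise disjunction of the two. If $u\in W_A\cap W_B$ is not a leaf, the strategy of the player moving at $u$ leads to a node $v\in W_A\cap W_B$ with $\sigma(v)<\sigma(u)$ lexicographically.

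\emph{Stages.} Put $h=\lceil\sqrt{\log n}\,\rceil$. Let $u\in W_A\cap W_B$ and $0\le k<K$. Alice's \emph{class} for $(u,k)$ consists of the $v\in W_A$ such that $\alpha(v)$ and $\alpha(u)$ share their first $k$ bits. A string of length at least $k$ is \emph{heavy} for her if it is a prefix of $\alpha(v)$ for more than a $1/h$ fraction of the class. A position $g>k$ is a \emph{fork} of hers if some string of length $g-1$ has two heavy extensions of length $g$. The heavy strings form a tree with fewer than $h$ leaves. So she has fewer than $h$ forks, and she owns all of them. The same definitions apply to Bob.

The \emph{exit} of $(u,k)$ is the least $\ell>k$ such that the prefix of length $\ell$ of $\alpha(u)$ or of $\beta(u)$ is not heavy for its player. That player then owns $\ell$. If there is no such $\ell$, the exit is $K$.

Let $g_1<\dots<g_e$ be the forks of both players. The \emph{true record} of $(u,k)$ is the tuple $(\pi,t_A,t_B,c,\ell,b)$ in which
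\begin{itemize}
\item $\pi\in\{A,B\}^e$ lists the owners of the forks;
\item $t_A=\sum_{\pi_i=A}i\,g_i$ and $t_B=\sum_{\pi_i=B}i\,g_i$;
\item $\ell$ is the exit and $b$ is the bit of $\sigma(u)$ at position $\ell$;
\item $c$ lists the bits of $\sigma(u)$ at the forks smaller than $\ell$.
\end{itemize}
The players can compute it with $O(h\log K)$ bits of communication.

A \emph{record} is any tuple of this format with $|c|\le|\pi|<2h$ and $0\le t_A,t_B\le4h^2K$. There are $2^{O(h)}K^3$ records. Alice \emph{accepts} a record for $(u,k)$ if $\ell>k$ and the following hold.
\begin{enumerate}
\item The number of indices $i$ with $\pi_i=A$ is the number of her forks. When these indices are assigned to her forks in increasing order, the sum of the products of index and fork is $t_A$.
\item Her fork with index $i$ is smaller than $\ell$ exactly if $i\le|c|$, and then $\alpha(u)$ has the bit $c_i$ there.
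\item The prefix of $\alpha(u)$ of length $\ell-1$ is heavy. If she owns $\ell$, then $\alpha(u)$ has the bit $b$ there and, unless $\ell=K$, its prefix of length $\ell$ is not heavy.
\end{enumerate}
Acceptance by Bob is symmetric. Acceptance depends on $u$ only through the first $\ell$ bits of $\sigma(u)$, and both players accept the true record.

Suppose both accept some record. By (3), its entry $\ell$ is the exit. If its entry $\pi$ is the true one, it is the true record. Otherwise the indices do not number the forks increasingly, and by the rearrangement inequality $t_A+t_B$ is strictly smaller than in the true record.

Order the records so that a \emph{larger} value of $t_A+t_B$ makes a record \emph{smaller}. Break ties by comparing lexicographically the words that consist of $c$ followed by the single letter $(\ell,b)$, where
\[
(1,0)<(2,0)<\dots<(K,0)<0<1<(K,1)<\dots<(2,1)<(1,1).
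\]
Break the remaining ties arbitrarily.

\emph{Claim.} Suppose both players accept a record $r$ with exit $\ell$ for $(u,k)$. Suppose $\sigma(v)<\sigma(u)$, with the first difference at a position $\lambda$ such that $k<\lambda\le\ell$. Then the true record of $(v,k)$ is smaller than $r$.

Indeed, $(u,k)$ and $(v,k)$ have the same classes, heavy strings and forks. If $r$ is not the true record of $(u,k)$, the sums decide. Otherwise the sums agree, the exit $\ell'$ of $(v,k)$ is at least $\lambda$, and the two words agree on the forks before $\lambda$. Consider their next letters. If $\lambda<\min(\ell,\ell')$, then $\lambda$ is a fork, and the letters are $0$ for $v$ and $1$ for $u$. If $\lambda=\ell$, the letter for $u$ is $(\lambda,1)$, while that for $v$ is a bit, or $(\lambda,0)$, or a pair with first entry $\ell'>\lambda$. If $\lambda=\ell'<\ell$, the letter for $v$ is $(\lambda,0)$, while that for $u$ is a bit or a pair with first entry $\ell$. In each case the letter for $v$ is smaller. This proves the claim.

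\emph{States.} A state is a tuple $(u;r_1,\dots,r_j)$ of a node and $j\ge0$ records, with exits $0=\ell_0<\ell_1<\dots<\ell_j$. Its rectangle consists of the inputs for which $u\in W_A\cap W_B$ and both players accept $r_i$ for $(u,\ell_{i-1})$, for all $i$. We keep only the states with nonempty rectangles. Each record with exit below $K$ shrinks one of the two classes by a factor of at least $h$, so $j\le1+2\log n/\log h$. Hence there are $n^{O(\log n/\log\log n)}$ states. Order them lexicographically by their sequences of records, counting a proper extension of a sequence as smaller. The entry node with no records has the full rectangle.

The protocol of a state is as follows. If $u$ is a leaf, output its index. Otherwise, if $\ell_j<K$, append the true record of $(u,\ell_j)$. If $\ell_j=K$, the player moving at $u$ announces the successor $v$ given by the strategy. The players find the first position $\lambda$ at which $\sigma(v)$ and $\sigma(u)$ differ, and the $i$ with $\ell_{i-1}<\lambda\le\ell_i$. They output $(v;r_1,\dots,r_{i-1},r')$, where $r'$ is the true record of $(v,\ell_{i-1})$. The first $i-1$ records are still accepted, and the new state is smaller by the claim. Each protocol uses $O(h\log K+\log n)=O(\log^{3/2}n)$ bits, so Proposition~\ref{prop:kw} gives the bound.
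\end{proof}

\subsection{Guarded Transformation for HES}

\begin{theorem}\label{thm:upper}
Every HES of size $n$ with $d$ priorities is equivalent to an $\varepsilon$-free HES with $O(nd)$ equations and of size $n^{O(\log n/\log\log n)}$.
\end{theorem}

\begin{proof}
Form a Boolean system on the pairs $(u,p)$ of a node and a priority. If $u$ is modal or a leaf, then $(u,p)$ is an input. Otherwise $(u,p)$ has the label and priority of $u$, and a successor $(u',\max(p,\Omega(u')))$ for each successor $u'$ of $u$. This system describes a play up to its next modal move and records the highest priority seen. Let $C_v$ be the circuit that Theorem~\ref{thm:circuit-upper} gives for the entry $(v,\Omega(v))$.

The new system has a variable $X_{v,p}$ of priority $p$ for each node $v$ and each $p\in[d]$. Its right-hand side is $C_v$, with each input $(u,p')$ replaced as follows. If $u$ is a leaf, use its label. If $u$ is modal with successor $u'$, use the modality of $u$ applied to $X_{u',p'}$. The entry is $X_{v_0,d}$, where $v_0$ is the old entry. This system is $\varepsilon$-free and has the stated size.

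Suppose Verifier has a winning strategy in the new game. From $X_{v,p}$ in a given state, it confines the play to a set of inputs of $C_v$. Setting just these inputs to true makes $C_v$ true. So in the old game she has a strategy from $v$ that either wins without a further modal move, or reaches a node $u$ with highest priority $p'$ such that $(u,p')$ is in this set. She plays these strategies one after another. A resulting play with infinitely many modal moves is cut into finite segments whose highest priorities are the priorities of the variables along a winning play of the new game. So she wins it, and she clearly wins all other resulting plays. The dual argument applies to Refuter, and determinacy gives the equivalence.
\end{proof}

\section{Lower Bounds}\label{sec:lower}

We first construct Boolean systems that need large monotone circuits. We then show that a guarded equivalent of a suitable closed system yields such a circuit.

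\subsection{A Family of Boolean Systems}

Let $m$ be sufficiently large, and put
\[
D=\lfloor\log m/\log\log m\rfloor,\qquad h=\lceil\log^4m\rceil,\qquad W=\lfloor D/40\rfloor,\qquad M=m^4.
\]
Note that $h^D\le2m^4$.

A \emph{vertex} is a word over $[h]$ of length at most $D$. A \emph{test} is an element of $E=[D]\times[h]$, and its first component is its \emph{depth}. For a vertex $u$ with $|u|<D$ and for $c\in[h]$, there is a \emph{descending move} from $u$ to $uc$, and an \emph{ascending move} to $u$ from every vertex with prefix $uc$. These moves use the test $(|u|+1,c)$. Given $x,y\in[m]^E$, a descending move with test $e$ is \emph{legal} if $x_e>y_e$, and an ascending one is legal if $x_e\le y_e$.

Every legal walk is finite, but to see this one has to remember the outcomes of all $D$ tests above a vertex. To force a circuit to do so, we hide the walk behind index gadgets, as in lifting theorems \cite{RM,GGKS}.

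A \emph{cell} is a pair of a vertex and a number in $[h]$. Let $C$ be the set of cells and $\gamma_0=(\varepsilon,1)$. Write $\gamma\to\gamma'$ if there is a move from the vertex of $\gamma$ to that of $\gamma'$. The Boolean system has the entry $\bigvee_{i\in[M]}X_{\gamma_0,i}$ and, for $\gamma\in C$ and $i\in[M]$, the nodes
\[
X_{\gamma,i}=\bigwedge_{\gamma\to\gamma'}\ \bigvee_{i'\in[M],\ t\in[m]}\bigl(z[\gamma,i,\gamma',i',t]\wedge X_{\gamma',i'}\bigr),
\]
where the $z[\cdots]$ are inputs. Number the tests injectively by $\iota\colon E\to\{0,\dots,Dh-1\}$ so that smaller depth means a larger number. If the move $\gamma\to\gamma'$ uses the test $e$, the innermost conjunction has priority $2(m\iota(e)+t)-1$ for a descending move and $2(m\iota(e)+t)$ for an ascending one. All other nodes have priority $1$. The system has size $m^{O(1)}$. Let $f_m$ be the function it computes.

We use two families of inputs. In both, $e$ denotes the test of $\gamma\to\gamma'$.
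\begin{itemize}
\item Let $x\in[m]^E$ and $\xi\colon C\to[M]$. The input $(x,\xi)$ sets $z[\gamma,i,\gamma',i',t]$ to $1$ exactly if $i=\xi(\gamma)$, $i'=\xi(\gamma')$ and $t=x_e$.
\item Let $\Sigma_\gamma$ consist of the $\gamma'$ with $\gamma\to\gamma'$, together with a symbol $\bot$ if $\gamma\ne\gamma_0$. Then $|\Sigma_\gamma|\le2h^2$. Let $y\in[m]^E$, and let $\zeta$ assign an element of $\Sigma_\gamma$ to each $(\gamma,i)\in C\times[M]$. The input $(y,\zeta)$ sets $z[\gamma,i,\gamma',i',t]$ to $0$ exactly if $\zeta(\gamma,i)=\gamma'$ and, in addition, either $\zeta(\gamma',i')=\bot$ or the move is illegal when $x_e=t$.
\end{itemize}

\begin{lemma}\label{lem:inputs}
We have $f_m(x,\xi)=1$ and $f_m(y,\zeta)=0$.
\end{lemma}

\begin{proof}
In an infinite sequence of moves, let $e=(k,c)$ be the test with the largest number that is used infinitely often. Eventually all tests have depth at least $k$. Moves of greater depth preserve the first $k$ letters of the vertex. So the moves of depth $k$ eventually come in pairs, a descending move followed by an ascending move with the same test. Hence $e$ is used infinitely often in both directions, and its moves decide the winner.

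On $(x,\xi)$, Verifier always chooses the values given by $\xi$ and $x$. Every leaf reached is true. In an infinite play the deciding priority is $2(m\iota(e)+x_e)$, which is even.

On $(y,\zeta)$, Refuter maintains $\zeta(\gamma,i)\neq\bot$ at $X_{\gamma,i}$ and chooses $\gamma'=\zeta(\gamma,i)$. After Verifier's reply he moves to the leaf if it is false, and continues otherwise. In an infinite play, the descending moves with test $e$ have $t>y_e$ and the ascending ones have $t\le y_e$. The deciding priority therefore belongs to a descending move and is odd.
\end{proof}

\subsection{From Circuits to Rankings}

A \emph{ranking} of size $S$ is a set of $S$ triples $(R,v,j)$, each consisting of a rectangle $R\subseteq[m]^E\times[m]^E$, a vertex and an integer, such that the functions
\[
\Phi_v(x,y)=\min\{j:(x,y)\in R\text{ for some triple }(R,v,j)\},\qquad\min\emptyset=\infty,
\]
satisfy the following at every $(x,y)$.
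\begin{itemize}
\item[(R1)] $\Phi_\varepsilon<\infty$.
\item[(R2)] If $\Phi_v<\infty$ and all descending moves from $\varepsilon$ to $vc$ are legal, then $\Phi_{vc}<\Phi_v$.
\item[(R3)] If there is a legal ascending move from $v$ to $u$, then $\Phi_u\le\Phi_v$.
\end{itemize}
The cores in the next proof are a variant of the finite limits used in bottleneck counting \cite{Hak,Juk}.

\begin{lemma}\label{lem:lift}
If $\mon(f_m)\le m^W/2$, then there is a ranking of size at most $m^{D/2}$.
\end{lemma}

\begin{proof}
Let $g_1,\dots,g_L$ be the gates of a circuit for $f_m$ in topological order, with output $g_L$ and $L\le m^W/2$. We regard partial maps from $C$ to $[M]$ as sets of pairs.

\emph{Cores.} Fix $x$, and let $\Xi_1$ be the set of all $\xi$. Given $\Xi_j$, call a partial map $T$ with $|T|\le W$ a \emph{core} of $g_j$ if the following holds: for every $F\subseteq C\times[M]$ with $|F|\le m^3$ and $F\cap T=\emptyset$, some $\xi\in\Xi_j$ satisfies $T\subseteq\xi$, $\xi\cap F=\emptyset$ and $g_j(x,\xi)=1$. Obtain $\Xi_{j+1}$ from $\Xi_j$ by removing each $\xi$ with $g_j(x,\xi)=1$ that contains no core of $g_j$.

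For each $T$ with $|T|\le W$ that is not a core of $g_j$, fix a set $F_T$ witnessing this. A removed $\xi$ that contains $T$ must meet $F_T$. Starting with $T=\emptyset$ and adding one pair at a time, we see that each removed $\xi$ extends one of at most $m^{3W}$ partial maps of size $W$. So each step removes density at most $(m^3/M)^W=m^{-W}$, and $\Xi_L$ has density at least $1/2$. The maps that meet a given $F$ have density at most $1/m$. By Lemma~\ref{lem:inputs}, $\emptyset$ is therefore a core of $g_L$.

\emph{Configurations.} A \emph{configuration} $(g,T,\rho)$ consists of a gate, a partial map $T$ with $|T|\le W$, and values $\rho(\gamma)\in\Sigma_\gamma$ for $\gamma\in\dom T$. There are at most $L(2h^2M|C|+1)^W\le m^{11W}$ configurations. Fix $y$. Say that $\zeta$ \emph{fits} the configuration if $g(y,\zeta)=0$ and $\zeta(\gamma,i)=\rho(\gamma)$ for all $(\gamma,i)\in T$.

Put $\eta=m^{-11W}/2$. Start with the set of all $\zeta$. As long as, for some configuration, the remaining $\zeta$ that fit it form a nonempty set of density below $\eta$ among all $\zeta$, remove them. Each configuration is treated at most once, so the final set $Z_y$ is nonempty.

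A configuration $(g,T,\rho)$ is \emph{live} for $(x,y)$ if
\begin{itemize}
\item[(a)] $T$ is a core of $g$ for $x$;
\item[(b)] some $\zeta\in Z_y$ fits it;
\item[(c)] whenever $\rho(\gamma)=\gamma'\ne\bot$, the move $\gamma\to\gamma'$ is legal, and $\rho(\gamma')\ne\bot$ if $\rho(\gamma')$ is defined.
\end{itemize}
Its \emph{heads} are $\gamma_0$ and the cells that occur as values of $\rho$.

The configuration $(g_L,\emptyset,\emptyset)$ is always live. A configuration at an input $z[\gamma,i,\gamma',i',t]$ never is. There (a) forces $x_e=t$ and $(\gamma,i),(\gamma',i')\in T$, as one sees by taking $F$ empty or a singleton. Then (b) contradicts (c).

\emph{Claim.} Let $(g_j,T,\rho)$ be live, and choose a legal move from the vertex of each head. Then there is a live configuration at a predecessor of $g_j$, each of whose heads is an old head or lies at the target vertex of a chosen move.

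To see this, we construct $\xi_r\in\Xi_j$ and $U_r\subseteq\xi_r$ for $r=1,\dots,m^2$. By (a), pick $\xi_r\supseteq T$ with $g_j(x,\xi_r)=1$ that avoids all earlier sets $U_{r'}\setminus T$. For each predecessor $g'$ of $g_j$ with $g'(x,\xi_r)=1$, the map $\xi_r$ contains a core of $g'$, because it was not removed. Let $U_r$ be the union of $T$ and one such core for each such $g'$. The sets $U_r\setminus T$ are pairwise disjoint and have size at most $2W$. In particular, the set to be avoided always has size at most $2Wm^2\le m^3$.

Extend $\rho$ to $\rho_r$ on $\dom U_r$ as follows. A new cell that is a head of $\rho$ is mapped to a cell outside $\dom U_r$ at the target of its chosen move. Such a cell exists since $h>3W$. Every other new cell is mapped to $\bot$. Then $\rho_r$ satisfies (c).

A uniformly random $\zeta$ agrees with $\rho_r$ on $U_r\setminus T$ with probability at least $(2h^2)^{-2W}\ge1/m$, and these events are independent for different $r$. The $\zeta$ for which all of them fail have density at most $\exp(-m)<\eta$. By (b), the $\zeta\in Z_y$ that fit $(g_j,T,\rho)$ have density at least $\eta$. So one of them agrees with some $\rho_r$ on all of $U_r$. As $g_j(x,\xi_r)=1$ and $g_j(y,\zeta)=0$, some predecessor $g'$ has $g'(x,\xi_r)=1$ and $g'(y,\zeta)=0$. This gate, its chosen core and the restriction of $\rho_r$ form the required configuration. The claim is proved.

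\emph{The ranking.} Call a cell \emph{$v$-safe} if its vertex is a prefix of $v$ or has a legal ascending move to a prefix of $v$. Let $\Phi_v(x,y)$ be the least $j$ such that some live configuration at $g_j$ has only $v$-safe heads.

The configuration $(g_L,\emptyset,\emptyset)$ gives (R1). For (R2), apply the claim. Choose the descending move towards $vc$ for the heads at prefixes of $v$, and a legal ascending move to a prefix of $v$ for the others. All resulting heads are $vc$-safe.

For (R3), let $uc$ be a prefix of $v$ and let the ascending moves with test $(|u|+1,c)$ be legal. Every prefix of $v$ is a prefix of $u$ or extends $uc$. So a $v$-safe cell is either $u$-safe for the same reason, or its vertex extends $uc$ and has a legal ascending move to $u$. Hence every $v$-safe cell is $u$-safe.

It remains to describe $\Phi_v$ by rectangles. Condition (a) depends only on $x$, and (b) only on $y$. Condition (c) and the safety of the heads are witnessed by the legality of at most $2W$ moves. Once we fix the tests of these moves and the values of $x$ on them, their legality depends only on $y$. There are at most $(|E|m+1)^{2W}\le m^{4W}$ ways to fix these data, and there are at most $m^5$ vertices. So $m^{11W+4W+5}\le m^{20W}\le m^{D/2}$ triples suffice.
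\end{proof}

\subsection{Rankings Are Large}

\begin{lemma}\label{lem:fool}
Every ranking has size at least $(m/4)^D$.
\end{lemma}

\begin{proof}
Let the size be $S\le m^D$. A \emph{situation} $(u,X,Y)$ consists of a vertex $u$ and sets $X,Y\subseteq[m]^E$ of density at least $(4Shm)^{-|u|}$, such that all descending moves from $\varepsilon$ to $u$ are legal throughout $X\times Y$. By (R1) and (R2), $\Phi_u$ is finite on $X\times Y$. We build a tree of situations with root $(\varepsilon,[m]^E,[m]^E)$. The children of a situation with $|u|<D$ are found in two steps.

First we make $\Phi_u$ constant. Go through the triples $(A\times B,u,j)$ in order of increasing $j$. If $A$ contains fewer than $|X|/(2S)$ of the remaining elements of $X$, discard them. Otherwise, if $B$ contains fewer than $|Y|/(2S)$ of the remaining elements of $Y$, discard those. Otherwise stop, and let $X'$ and $Y'$ be the remaining elements in $A$ and $B$. We must stop at some triple, since otherwise a pair would remain that lies in none of the rectangles. The earlier rectangles miss $X'\times Y'$, so $\Phi_u$ is constant on it.

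Next we find a test on which $X'$ and $Y'$ take most values. For $c\in[h]$, let $e_c=(|u|+1,c)$. Call $t$ \emph{popular} for $X'$ at $c$ if at least a $1/(2hm)$ fraction of $X'$ has $x_{e_c}=t$. At least half of $X'$ takes popular values at every $c$, and this half has density at least $(4Shm)^{-D}$. If $k$ indices $c$ have fewer than $3m/4$ popular values, then $(3/4)^k\ge(4Shm)^{-D}$. Hence $k=O(\log^3m)<h/2$. The same holds for $Y'$. So we can fix a $c$ at which both sets have at least $3m/4$ popular values.

There are at least $m-1-m/2\ge m/4$ values $t\in[m-1]$ such that, at $c$, the value $t+1$ is popular for $X'$ and $t$ is popular for $Y'$. Each gives a child situation
\[
\bigl(uc,\ \{x\in X':x_{e_c}=t+1\},\ \{y\in Y':y_{e_c}=t\}\bigr).
\]

The tree has at least $(m/4)^D$ leaves. For each leaf $(v,X,Y)$, choose a pair in $X\times Y$ and a triple that attains $\Phi_v$ at this pair. Suppose two leaves, with pairs $(x,y)$ and $(\tilde x,\tilde y)$, receive the same triple $(R,v,j)$. Let $u,X',Y',c$ be the data at the situation where their branches part, and let $t<\tilde t$ be their values there. Let $j_u$ be the constant value of $\Phi_u$ on $X'\times Y'$. By (R2),
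\[
j=\Phi_v(x,y)<\Phi_u(x,y)=j_u.
\]
The pair $(x,\tilde y)$ lies in both $R$ and $X'\times Y'$. It has $x_{e_c}=t+1\le\tilde t=\tilde y_{e_c}$, so the ascending move from $v$ to $u$ is legal for it. By (R3),
\[
j_u=\Phi_u(x,\tilde y)\le\Phi_v(x,\tilde y)\le j,
\]
a contradiction. So different leaves receive different triples.
\end{proof}

Since $(m/4)^D>m^{D/2}$, Lemmas~\ref{lem:lift} and~\ref{lem:fool} give the counterpart of Theorem~\ref{thm:circuit-upper}.

\begin{theorem}\label{thm:circuit-lower}
The function $f_m$ is computed by a Boolean HES of size $m^{O(1)}$, and $\mon(f_m)\ge m^{\Omega(\log m/\log\log m)}$.
\end{theorem}

\subsection{From Guarded Systems to Monotone Circuits}

The notation of this subsection is independent of the previous three. Let a Boolean HES compute a function $f\colon\{0,1\}^N\to\{0,1\}$ that is not constant. Substituting for its inputs and adding an outermost equation gives the closed HES
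\[
\varphi_f=\mu X.\ q\vee f\bigl(\dia bX,\ \dia a\dia bX,\ \dots,\ \dia a^{N-1}\dia bX\bigr).
\]
A guarded equivalent of $\varphi_f$ may use $\overline q$ and may contain nodes for the negation of $\varphi_f$. So it need not contain a monotone circuit for $f$ in any evident way, and we extract one indirectly.

We call elements of $\{0,1\}^N$ \emph{letters}. A letter is \emph{positive} if $f$ is $1$ on it, and \emph{negative} otherwise. The all-zero letter $\mathbf0$ is negative and the all-one letter $\mathbf1$ is positive. The covering step in the next proof follows the argument of Fortnow and Santhanam on instance compression \cite{FS}.

\begin{lemma}\label{lem:compress}
Let $H$ be a monotone circuit of size $c$ with at most $k$ outputs whose input is a word of $2k$ letters. Suppose that $H(v)$ determines whether $v$ contains a positive letter. Then $\mon(f)=O(N(c+k))$.
\end{lemma}

\begin{proof}
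Let $Y$ be a nonempty set of negative letters, and draw $v_1,\dots,v_{2k}$ from $Y$ independently and uniformly. The vectors $H(v_1\cdots v_j\mathbf0\cdots\mathbf0)$, for $j=0,\dots,2k$, form an increasing chain, which has at most $k$ strict steps. By averaging, there are $j$ and $v_1,\dots,v_{j-1}\in Y$ such that the map
\[
G(z)=H(v_1\cdots v_{j-1}\,z\,\mathbf0\cdots\mathbf0)
\]
satisfies $G(z)=G(\mathbf0)$ for at least half of the $z\in Y$. For positive $z$ we have $G(z)\ge G(\mathbf0)$ and $G(z)\ne G(\mathbf0)$. So the disjunction of the outputs of $G$ that vanish at $\mathbf0$ is $1$ on all positive letters and $0$ on at least half of $Y$. Start with all negative letters and repeat with those not yet rejected. The conjunction of at most $N+1$ such circuits computes $f$.
\end{proof}

\begin{theorem}\label{thm:extract}
If a guarded HES of size $s$ is equivalent to $\varphi_f$ on all finite deterministic LTS, then $\mon(f)=O(N^2s^6)$.
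\end{theorem}

\begin{proof}
Let the guarded system have node set $Q$, entry $r_0$ and priorities in $[d]$, where $d\le s+1$. Put $k=s^2d$ and $l=2k$. We construct a circuit $H$ as in Lemma~\ref{lem:compress}.

\emph{Junctions and types.} A \emph{junction} is a path of $N$ states joined by $a$-transitions, in which no proposition holds. Its $i$-th state has one $b$-transition, leading to the $i$-th \emph{child}. The \emph{goal} is a state that satisfies $q$ and has no transitions. A \emph{place} is the goal or the first state of a junction. We consider finite LTS built from these parts in which every child is a place. On places, $\varphi_f$ is the least assignment of truth values that makes the goal true and gives each junction the value of $f$ on its children.

For $T_1,\dots,T_N\subseteq Q\times[d]$, let $\delta(T_1,\dots,T_N)$ be the set of all $(r,p)$ such that Verifier, starting at node $r$ in the first state of a junction, can force the following. Either she wins inside the junction, or the play leaves to the $i$-th child, for some $i$, at a node $r'$ with $(r',p')\in T_i$. Here $p'$ is the maximum of $p$ and the priorities seen inside the junction. By guardedness, the game inside a junction is acyclic. So $\delta$ is computed by a monotone circuit of size $O(Nsd)$.

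The \emph{type} $\tp(t)$ of a place $t$ is the set of all $(r,p)\in Q\times[d]$ such that Verifier wins from $(t,r)$. The type of a junction is $\delta$ applied to the types of its children. Put $\Delta(T)=\delta(T,\dots,T)$. As $\Delta$ acts on a finite set, we can fix $P\ge l$ with $\Delta^{2P}=\Delta^P$.

\emph{A model of $\varphi_f$.} Let $w^+=w_1\cdots w_R$ be the concatenation of the words $\mathbf1^Pz^P\mathbf1^P$ over all positive letters $z$, and let $K=2^{sd}+1$. Take junctions $t_0,\dots,t_{KR-1}$, the goal $t_{KR}$, and junctions $o_1,\dots,o_{R-1}$. Put $o_R=t_0$. For $j<R$, all children of $o_j$ are $o_{j+1}$. For $n\equiv j-1\pmod R$ with $j\in[R]$, the $i$-th child of the junction $t_n$ is $t_{n+1}$ if $(w_j)_i=1$, and $o_j$ otherwise. All letters $w_j$ are positive. So backward induction shows that $\varphi_f$ holds at every $t_n$, and then at every $o_j$.

Let $B=\tp(t_0)$. Then $(r_0,1)\in B$ and $\tp(o_j)=\Delta^{R-j}(B)$. Since $w^+$ begins with $\mathbf1^P$, we have $B=\Delta^P(\tp(t_P))$ and hence $\Delta^P(B)=B$. We claim that
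\begin{equation}\label{eq:types}
\tp(t_j)=\Delta^{R-j}(B)\qquad(0\le j\le R).
\end{equation}
Applying $\delta$ along $R$ consecutive junctions, with the types of the $o_j$ as fixed arguments, gives one map $F$ with $\tp(t_{iR})=F(\tp(t_{(i+1)R}))$ for all $i<K$. It satisfies $F(B)=\Delta^R(B)=B$. By the choice of $K$, the set $\tp(t_R)=F^{K-1}(\tp(t_{KR}))$ lies on a cycle of $F$. Its image is the fixed point $B$, so $\tp(t_R)=B$. Now \eqref{eq:types} follows by downward induction.

\emph{Games on words.} For $T\subseteq B$ and a word $w$ of letters, define $w\cdot T$ by $\varepsilon\cdot T=T$ and
\[
zw\cdot T=\delta(T_1,\dots,T_N),\qquad
T_i=\begin{cases}\Delta^{|w|}(B)&\text{if }z_i=1,\\ w\cdot T&\text{if }z_i=0.\end{cases}
\]
By induction, $w\cdot T\subseteq\Delta^{|w|}(B)$. Hence $w\cdot T$ is monotone both in $T$ and in the bits of $w$. Moreover, $\mathbf0w\cdot T=\Delta(w\cdot T)$, and $ww'\cdot T=w\cdot(w'\cdot T)$ if $P$ divides $|w'|$. For a word $v$ of length $l$, put $\hat v=\mathbf0^Pv\,\mathbf0^{2P-l}$. Since $\Delta^{2P}=\Delta^P$,
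\begin{equation}\label{eq:pad}
\mathbf0^{iP}\,\hat v\,\mathbf0^{i'P}\cdot T=\hat v\cdot T\qquad(i,i'\ge0).
\end{equation}

For a nonempty word $w$ whose length is divisible by $P$, let $\mathcal G(w)$ be the following finite parity game, started at $r_0$. At $r$, Verifier picks a set $T\subseteq B$ with $(r,1)\in w\cdot T$. Refuter picks $(r',p)\in T$. The round has priority $p$, and play continues at $r'$. A player who cannot move loses.

\emph{Claim 1.} If $v$ has length $l$ and contains a positive letter, then Verifier wins $\mathcal G(\hat v)$.

By monotonicity, \eqref{eq:pad} and the choice of $w^+$, it suffices to show that she wins $\mathcal G(w)$ for each word $w=\mathbf0^{j-1}w_j\mathbf0^{R-j}$. Fix a positional strategy that wins from all her winning positions on the LTS above. Let $(r,1)\in B$, and consider the plays from $(t_0,r)$ that follow this strategy. Let $T$ be the set of all $(r',p)$ such that one of them is at $(t_0,r')$ after passing through $R$ junctions, with highest priority $p$. Then $T\subseteq B$.

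Let $U_n=w'\cdot T$, where $w'$ is $w$ without its first $n$ letters. We show the following by downward induction on $n$. If, after $n$ junctions, such a play is at $(o_n,r')$, or at $(t_n,r')$ with $n<j$, and its highest priority so far is $p$, then $(r',p)\in U_n$. For $n=0$ we take $p=1$. For $n=R$ the statement is the definition of $T$. For smaller $n$, Verifier follows her strategy through the next junction. If the induction hypothesis covers the exit, the resulting pair lies in $U_{n+1}$, which is contained in every argument of $\delta$ in the definition of $U_n$. The only other exit leads to $t_j$, with $n+1=j$, in a direction $i$ with $(w_j)_i=1$. The pair then lies in $\tp(t_j)$, which is the $i$-th argument by \eqref{eq:types}.

Thus $(r,1)\in w\cdot T$, and Verifier may pick $T$ at $r$. If she always does so, every infinite play of $\mathcal G(w)$ expands to a play that follows her winning strategy. This proves Claim~1.

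Let $w^-$ be the concatenation of the words $\hat v$ over all words $v$ of $l$ negative letters.

\emph{Claim 2.} Refuter wins $\mathcal G(w^-)$.

Add to the LTS a cycle of junctions $c_0,c_1,\dots,c_{|w^-|}=c_0$. Let the $i$-th child of $c_{n-1}$ be $c_n$ if the $i$-th bit of the $n$-th letter of $w^-$ is $0$. Otherwise let it be the place $o_j$ with $j\in[P]$ and $j\equiv n\pmod P$, whose type is $\Delta^{|w^-|-n}(B)$. All letters of $w^-$ are negative. So making the new places false and the old ones true is a solution of the equations for $\varphi_f$, and $\varphi_f$ fails at $c_0$.

If $(r,1)\in w^-\cdot T$, then from $(c_0,r)$ Verifier can force the play to end in her favour, or to leave the cycle in a winning position, or to return to $c_0$ with a node and highest priority that form a pair in $T$. A winning strategy for her in $\mathcal G(w^-)$ would therefore win from $(c_0,r_0)$. This contradicts the equivalence with $\varphi_f$ and proves Claim~2.

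\emph{The circuit.} Fix a positional winning strategy of Refuter in $\mathcal G(w^-)$, and let $Q_0\ni r_0$ be the set of nodes that are reached when he follows it. For $r\in Q_0$, let $A_r\subseteq B$ be the set of his answers to Verifier's possible moves at $r$, and put $B_r=B\setminus A_r$. Then $(r,1)\notin w^-\cdot B_r$, since his answer to $B_r$ would lie in both $A_r$ and $B_r$. We claim that, for words $v$ of length $l$,
\begin{equation}\label{eq:test}
v\text{ contains a positive letter}\iff(r,1)\in\hat v\cdot B_r\text{ for some }r\in Q_0.
\end{equation}
If all letters of $v$ are negative, replace the other blocks of $w^-$ by zeros. Monotonicity and \eqref{eq:pad} give $\hat v\cdot B_r\subseteq w^-\cdot B_r$, so the right side fails. Conversely, suppose the right side fails. Then every move of Verifier at a node $r\in Q_0$ in $\mathcal G(\hat v)$ meets $A_r$, and Refuter can answer in $A_r$. Every resulting sequence of nodes and priorities also arises under his winning strategy in $\mathcal G(w^-)$. So he wins $\mathcal G(\hat v)$, and by Claim~1 the word $v$ has no positive letter.

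Let $H(v)$ be the tuple of the sets $v\,\mathbf0^{2P-l}\cdot B_r$ for $r\in Q_0$. It has at most $k$ bits. Applying $\Delta^P$ to its components gives the sets $\hat v\cdot B_r$. So by \eqref{eq:test}, $H(v)$ determines whether $v$ contains a positive letter. Each component arises from the constant set $\Delta^{2P-l}(B_r)$ by $l$ applications of $\delta$. The $i$-th argument of each application is the previous set, joined with a constant set if the $i$-th bit of the current letter is $1$. Hence $H$ has a monotone circuit of size $O(s\cdot l\cdot Nsd)=O(Ns^6)$, and Lemma~\ref{lem:compress} applies.
\end{proof}

\subsection{The Optimal Blowup}

\begin{theorem}\label{thm:main}
Let $g(n)$ be the least number such that every HES of size at most $n$ has an equivalent guarded HES of size at most $g(n)$. Then
\[
g(n)=n^{\Theta(\log n/\log\log n)}.
\]
The upper bound is attained with $\varepsilon$-free systems. The lower bound holds for closed systems with one proposition and two actions, even if equivalence is required only on finite deterministic LTS.
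\end{theorem}

\begin{proof}
The upper bound is Theorem~\ref{thm:upper}. For the lower bound, there is a constant $c$ such that the size of $\varphi_{f_m}$ and the number of inputs of $f_m$ are at most $m^c$. By Theorems~\ref{thm:circuit-lower} and~\ref{thm:extract}, every guarded equivalent of $\varphi_{f_m}$ has size $m^{\Omega(\log m/\log\log m)}$. Take $m=\lfloor n^{1/c}\rfloor$.
\end{proof}

\begin{corollary}\label{cor:formats}
The optimal size of a guarded transformation is also $n^{\Theta(\log n/\log\log n)}$ for formulas in vectorial form, and for plain formulas when input and output are measured by closure size.
\end{corollary}

\begin{proof}
It suffices that these formats translate to and from HES with polynomial overhead and without losing guardedness. A vectorial formula is a special HES, and \cite[Lemma~3.5]{BFL} gives such a translation in the other direction. For closure size, \cite{KMV} gives linear translations in both directions. One takes the closure graph, where every cycle traverses a path from a binder to its variable. The other solves the system by substitution, so every path from a binder to its variable follows a closed walk in the graph. Hence both preserve guardedness.
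\end{proof}

The same example makes \cite[Thm.~4.3]{BFL} unconditional. The use of self-loops is taken from the proof given there.

\begin{corollary}\label{cor:flat}
There are $\varepsilon$-free HES of size at most $n$ such that every equivalent well-named plain formula has $n^{\Omega(\log n/\log\log n)}$ subformulas.
\end{corollary}

\begin{proof}
In the equations of $\varphi_{f_m}$, put $\dia c$ before every occurrence of a variable, where $c$ is a new action. The result is $\varepsilon$-free. It agrees with $\varphi_{f_m}$ whenever the $c$-transitions form the identity relation. So erasing all $c$-modalities from an equivalent plain formula gives a plain formula, no larger, that is equivalent to $\varphi_{f_m}$. A well-named plain formula has an equivalent guarded HES of size polynomial in its number of subformulas \cite{SN,KMV}. Now the lower bound for $\varphi_{f_m}$ applies.
\end{proof}

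\section{Conclusion}\label{sec:concl}

Sections~\ref{sec:upper} and~\ref{sec:lower} determine the size of an optimal guarded transformation, up to a constant factor in the exponent, for HES, vectorial form and closure size. Table~\ref{tab:state} compares this with earlier results.

\begin{table}[ht]
\begin{tabular}{lll}
 & earlier & here\\ \hline
upper bound & exponential \cite{BFL,KMV}; & $n^{O(\log n/\log\log n)}$\\
 & $n^{O(\log n)}$ implicit in \cite{ANP,HS,JMT} & \\
lower bound & as hard as parity games \cite{BFL,KMV} & $n^{\Omega(\log n/\log\log n)}$\\ \hline
\end{tabular}
\medskip
\caption{Guarded transformation for HES.}\label{tab:state}
\end{table}

\paragraph*{Consequences.}
In these formats, guardedness cannot be assumed at polynomial cost, however fast parity games can be solved. The same holds for the absence of $\varepsilon$-transitions in symmetric alternating parity automata. By Theorem~\ref{thm:upper}, quadratically many states suffice to remove them, so the superpolynomial cost lies in the transition conditions.

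\paragraph*{Further Research.}
Our bounds concern size. A transformation of optimal size is computable, because equivalence is decidable, but we have not shown that it can be computed in time comparable to its output. We have also not settled the other question of \cite{BFL}, whether plain formulas have guarded plain equivalents with polynomially many subformulas. Our lower bound cannot apply there, since such formulas have small guarded HES. Finally, the bound of Corollary~\ref{cor:flat} is still far from the exponential upper bound for unravelling an HES.

\end{document}
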